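\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hF}{\widehat{F}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Mean indices and Brieskorn spheres]{On the Invariance of Negative Mean Indices and the Contact Classification of Brieskorn Spheres}
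\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The mean Euler characteristic of an asymptotically finite contact manifold is a signed sum of reciprocals of mean indices. For Liouville fillable manifolds, we prove that the negative part of this sum is a contact invariant term by term. For a periodic Reeb flow with negative mean index, we show that the contact structure determines the normalized periods, together with the dimension and total Betti number of the manifold of orbits of each period. As a consequence, a Brieskorn rational homology sphere $\Sigma(a_0,\dots,a_n)$ with $n\geq 3$ and $\sum 1/a_i<1$ is contactomorphic to no other Brieskorn manifold. The proofs use torsion at large primes in equivariant symplectic homology.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
In this paper, we classify up to contactomorphism the Brieskorn spheres of general type, in all dimensions at least five. For integers $a_0,\dots,a_n\geq 2$, the Brieskorn manifold
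\[
\Sigma(a)=\{z_0^{a_0}+\dots+z_n^{a_n}=0\}\cap S^{2n+1}
\]
carries a natural contact structure. We say that it is of \emph{general type} if $\sum 1/a_i<1$. This holds, for instance, when all exponents exceed $n+1$. For each $n\geq3$, infinitely many of these manifolds are homotopy spheres, and they fall into finitely many diffeomorphism types. We prove that their contact structures remember all of the exponents.

Brieskorn manifolds have been the standard test for contact invariants since Ustilovsky \cite{Us} used them to find infinitely many contact structures on spheres in one almost contact class. Further families were distinguished in \cite{vK,KK,BMK,Ue}. Many of these results rest on the mean Euler characteristic (MEC), introduced by van Koert \cite{vKt}. Its main advantage is that it can be computed without knowing any differential. Ginzburg and Kerman \cite{GK} expressed it through mean indices for flows with finitely many simple closed orbits, and Espina \cite{Es} extended their formula to asymptotically finite and Morse--Bott contact manifolds. However, the MEC is a single number, and different Brieskorn spheres can share it; see Example~\ref{ex:same}.

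We show that the orbit data entering Espina's formulas contain much more. When the mean indices are negative, they are individually contact invariants, once counted with signs. The resulting invariants are as easy to compute as the MEC.

The idea is as follows. A good orbit of multiplicity $h$ contributes a group $\Z/h$ to Tate homology over the integers. After localizing at a large prime $p$, only $p$-th iterates remain visible. Their degrees form clusters at distances of order $p$ from each other, so the bounded difference between degree and mean index becomes negligible. To isolate one cluster, we have to cut the chain complex near a prescribed degree without separating the generators of any orbit. This is possible for negative mean indices, because the differential lowers the period while iteration lowers the index.

Symplectic Tate homology is due to Albers--Cieliebak--Frauenfelder \cite{ACF} and Zhao \cite{Zh}, following a suggestion of Seidel \cite{Se}. That local equivariant homology sees multiplicities is known from \cite{BO,Zh}; see also \cite{CK}. Passing to $p$-th iterates is inspired by Smith theory in Floer homology \cite{Se2,SZ} and its use for Reeb flows in \cite{CGG}, although we need no localization theorem. The new point is that for negative mean indices this local information can be recovered from the unfiltered theory, which does not depend on the contact form.

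\subsection{Main results}
Throughout, $(M^{2n-1},\xi)$, $n\geq2$, is the contact boundary of a Liouville domain $W$ with $c_1(W)=0$. We fix a trivialization of the complex determinant bundle of $TW$ and use it to grade all closed Reeb orbits, contractible or not. When $H^1(M;\Z)=0$, the indices depend neither on this choice nor on~$W$.

Suppose that $(M,\xi)$ is asymptotically finite in the sense of \cite{Es}; the definition is recalled in Section~\ref{sec:AFdef}. Thus $\xi$ comes with a sequence of contact forms and finitely many principal orbits. Each principal orbit has an asymptotic mean index $\Delta_i\neq0$, a sign $\sigma_i$, and a type, I or II. Set
\begin{equation}\label{eq:Z}
Z(z)=\sum_{\substack{\Delta_i<0\\ \text{type I}}}\frac{\sigma_i}{|\Delta_i|^{z}}
+\bigl(1-2^{-z}\bigr)\sum_{\substack{\Delta_i<0\\ \text{type II}}}\frac{\sigma_i}{|\Delta_i|^{z}} .
\end{equation}
By \cite[Theorem 1.1]{Es}, the value $Z(1)$ is the negative MEC, up to an overall sign convention.

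\begin{theorem}[Invariance: asymptotically finite version]\label{thm:AF}
The function $Z$ does not depend on the sequence of contact forms for $\xi$ used to define it.
\end{theorem}

The functions $z\mapsto|\Delta|^{-z}$ are linearly independent. So, for example, if all principal orbits have type I, then for each $\Delta<0$ the signed number of principal orbits with asymptotic mean index $\Delta$ is a contact invariant.

For periodic flows we obtain more. Suppose that $M$ is connected and the Reeb flow of $\alpha$ is periodic. Then the mean index of a closed orbit is a constant multiple of its period. We call $\alpha$ \emph{negative} if the constant is negative, and \emph{normalized} if it equals $-1$. Let $N_T$ be the fixed point set of the time-$T$ flow, and let $S_T=N_T/S^1$ be the corresponding Reeb orbifold. Cap product with the Euler class of $N_T\to S_T$ is a nilpotent endomorphism $e$ of $H_*(S_T;\Q)$.

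\begin{theorem}[Invariance: periodic version]\label{thm:per}
Assume that $M$ is connected and $TW$ is symplectically trivial. Let $\alpha$ and $\alpha'$ be contact forms for $\xi$ with periodic Reeb flows. If $\alpha$ is negative, then so is $\alpha'$. If both are normalized, then they have the same set of periods, and for each period $T$,
\[
H_*(S_T;\Q)\cong H_*(S'_T;\Q)
\]
as $\Z/2$-graded $\Q[e]$-modules. In particular, $N_T$ and $N'_T$ have the same dimension and the same total Betti number.
\end{theorem}

Here the dimension of a disconnected manifold is the largest dimension of its components. Our main application is the following.

\begin{theorem}[Classification]\label{thm:Br}
Let $n\geq3$, and let $\Sigma(a_0,\dots,a_n)$ be a Brieskorn manifold of general type which is a rational homology sphere. Then a Brieskorn manifold $\Sigma(b_0,\dots,b_n)$ is contactomorphic to $\Sigma(a)$ if and only if $b$ is a permutation of $a$.
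\end{theorem}

Thus, within this class, the abstract contact link determines the singularity, and with it the Milnor number and the multiplicity. The new invariants also behave simply under subcritical surgery.

\begin{corollary}\label{cor:surgery}\leavevmode
\begin{enumerate}
\item Let $W'$ be obtained from $W$ by attaching subcritical handles over which the trivialization extends. If $\partial W$ and $\partial W'$ are asymptotically finite, then they have the same function $Z$.
\item Let $M_1$ and $M_2$ satisfy the hypotheses of Theorem~\ref{thm:per} and carry negative periodic contact forms. Then no Reeb flow on $M_1\# M_2$ is periodic. In particular, a connected sum of two Brieskorn manifolds of general type is never a Brieskorn manifold.
\end{enumerate}
\end{corollary}

Buck and Zehmisch \cite{BZ} had found examples of connected sums of Brieskorn $5$-spheres which are not Brieskorn.

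\begin{remark}
Negativity cannot be dropped from Theorems~\ref{thm:AF} and~\ref{thm:per}: ellipsoids give contact forms on the standard sphere with many different collections of positive mean indices. Accordingly, we do not prove Theorem~\ref{thm:Br} when $\sum1/a_i\geq1$. In dimension five and for pairwise coprime exponents, the remaining cases can be settled by the MEC; see Example~\ref{ex:five}.
\end{remark}

\begin{remark}
The filling is needed only for the proofs, and the invariants do not depend on it beyond the grading. We use Hamiltonian Floer theory on exact manifolds, so no virtual techniques are involved. Triviality of $TW$ enters only through the orientation statement quoted in (S4) below.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes conventions and lists the facts from Floer theory that we use. In Section~\ref{sec:torsion} we define torsion groups attached to a Liouville domain. We compute them for asymptotically finite boundaries in Section~\ref{sec:AF} and for periodic flows in Section~\ref{sec:per}, which proves Theorems~\ref{thm:AF} and~\ref{thm:per}. Corollary~\ref{cor:surgery} is proved in Section~\ref{sec:handles} and Theorem~\ref{thm:Br} in Section~\ref{sec:Br}. Section~\ref{sec:ex} contains examples.

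\section{Preliminaries}\label{sec:prelim}

\subsection{Indices of closed Reeb orbits}
We write $\Delta(\gamma)$ for the mean index of a closed Reeb orbit and, when $\gamma$ is non-degenerate, $\mu(\gamma)$ for its Conley--Zehnder index. They satisfy
\begin{equation}\label{eq:index}
\Delta(\gamma^h)=h\Delta(\gamma),\qquad |\mu(\gamma)-\Delta(\gamma)|<n-1 .
\end{equation}
As in \cite{Es}, the sign of $\gamma$ is $\sigma(\gamma)=(-1)^{\mu(\gamma)+n-3}$. A simple orbit $\gamma$ has \emph{type I} if $\mu(\gamma^2)-\mu(\gamma)$ is even, and \emph{type II} otherwise. Even iterates of type II orbits are \emph{bad}, and all other orbits are \emph{good}. The good iterates of a simple orbit all have the same sign. If $\gamma$ is simple, we call $h$ the \emph{multiplicity} of $\gamma^h$.

\subsection{$S^1$-complexes}
By an \emph{$S^1$-complex} we mean a graded free abelian group $C$ with a finite homogeneous basis, together with maps $\partial_j$ of degree $2j-1$, $j\geq0$, such that $\partial=\sum u^j\partial_j$ is a differential on
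\[
\widehat C=C[u,u^{-1}],\qquad \deg u=-2 .
\]
The \emph{Tate homology} $\hH_*(C)$ is the homology of $\widehat C$. It is $2$-periodic, so a short exact sequence of $S^1$-complexes gives a cyclic six-term exact sequence. The \emph{Borel homology} is the homology of $\widehat C/uC[u]$. Since $C$ has finite rank, Borel and Tate homology agree in all large degrees. We write $G_{(p)}=G\otimes\Zp$ for the localization of an abelian group at a prime $p$. This is an exact functor.

\subsection{Equivariant symplectic homology}\label{sec:SH}
Let $\alpha$ be a contact form for $\xi$ which is either non-degenerate or periodic. We realize $(M,\alpha)$ as the boundary of a Liouville domain with the same completion as $W$. Let $L>0$ be a number which is not a period. A small perturbation of the usual convex Hamiltonian of slope $L$ gives an $S^1$-complex $C(\alpha,L)$ over $\Z$, whose operator $\partial_0$ is the Floer differential. We use the following standard facts. For (S1) and (S2), see \cite{Se,BO,Zh,GH}.

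\begin{itemize}
\item[(S1)] The basis of $C(\alpha,L)$ is divided into \emph{blocks}. One block consists of critical points, and is assigned period and mean index $0$. In addition, there is one block for each closed orbit of period less than $L$ if $\alpha$ is non-degenerate, and one for each non-empty $N_T$ with $0<T<L$ if $\alpha$ is periodic. The generators in a block of mean index $\Delta$ have degrees in $[\Delta-n,\Delta+n]$. Each $\partial_j$ maps a block into the span of that block and of blocks with strictly smaller period. In particular, each block is itself an $S^1$-complex.

\item[(S2)] For $L<L'$, the continuation map identifies $C(\alpha,L)$, up to quasi-isomorphism of $S^1$-complexes, with the span of the blocks of period less than $L$ in $C(\alpha,L')$. For each $l\geq1$, the graded $\Z[u]$-module
\[
A^l_*(W)=\varinjlim_L H_*\bigl(C(\alpha,L)[u]/u^l\bigr)
\]
depends only on the completion of $W$ and the trivialization, and not on $\alpha$. Up to a shift, it is the group $SH^{S^1,\,l-1}_*(W)$ of \cite{BO}. For $l=1$ it is symplectic homology.

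\item[(S3)] The block of a non-degenerate orbit $\gamma$ of multiplicity $h$ has two generators $\check\gamma$ and $\hat\gamma$, of degrees $\mu(\gamma)$ and $\mu(\gamma)+1$. The only non-zero operation within the block is $\partial_1\check\gamma=\pm h\hat\gamma$ if $\gamma$ is good, and $\partial_0\hat\gamma=\pm2\check\gamma$ if $\gamma$ is bad; see \cite{BO,Gu,Zh}.

\item[(S4)] Let $\alpha$ be periodic and $TW$ trivial. Then the Borel homology of the block $N_T$ is
\[
\bigoplus_{N} H^{S^1}_{*-\nu(N)}(N;\Z),\qquad \nu(N)=\mu_{RS}(N)-\tfrac12\dim (N/S^1).
\]
Here $N$ runs over the components of $N_T$, the group $S^1=\R/T\Z$ acts by the Reeb flow, and $\mu_{RS}$ is the Robbin--Salamon index. This is the first page of the Morse--Bott spectral sequence of \cite[Section 5 and Appendix B]{KK}; see also \cite[Theorem 4.35]{BMK}.
\end{itemize}

The references for (S4) assume that the linearized flow is complex linear. This can always be arranged, since a periodic Reeb flow preserves a compatible complex structure on $\xi$. The linearized flow is then unitary. If $\dim(N/S^1)=2d$, exactly $n-1-d$ complex eigenvalues of the return map differ from $1$. Hence $\mu_{RS}(N)\equiv n-1-d$ modulo $2$, and
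\begin{equation}\label{eq:parity}
\nu(N)\equiv n-1 \pmod 2 .
\end{equation}

\section{The torsion groups of a Liouville domain}\label{sec:torsion}

\subsection{Definition}
Let $C$ be an $S^1$-complex, and put $V^j=u^jC[u]\subset\widehat C$. For integers $k$ and $c\geq1$, set
\[
\T_k(C;c)=\im\Bigl(H_k\bigl(V^{-c}/V^{3c}\bigr)\longrightarrow H_k\bigl(V^{-3c}/V^{c}\bigr)\Bigr),
\]
where the map is induced by inclusion. Both quotients are shifted copies of $C[u]/u^{4c}$, and under these identifications the map is multiplication by $u^{2c}$. Accordingly, we set
\[
\T_k(W;c)=\im\Bigl(u^{2c}\colon A^{4c}_{k-2c}(W)\longrightarrow A^{4c}_{k-6c}(W)\Bigr).
\]

In degrees $k-1$, $k$ and $k+1$, the two quotients involve only generators of $C$ with degrees in $[k-7c,k+7c]$. It follows from (S2) that
\begin{equation}\label{eq:finiteL}
\T_k(W;c)\cong\T_k\bigl(C(\alpha,L);c\bigr)
\end{equation}
whenever all blocks of $\alpha$ with a generator in this range have period less than $L$.

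\begin{definition}\label{def:T}
Let $s<0$ be a real number, $p$ a prime and $\epsilon\in\Z/2$. Put $c=\lfloor\sqrt p\rfloor$, and let $k$ be the element of $\{\lfloor ps\rfloor,\lfloor ps\rfloor+1\}$ with parity $\epsilon$. We define
\[
\T_\epsilon(W;s,p)=\T_k(W;c)_{(p)} .
\]
\end{definition}

By (S2), these groups do not depend on a contact form. All we need from the choice of $c$ is that $c\to\infty$ and $c/p\to0$ as $p\to\infty$.

\subsection{The cutting lemma}
Write $C_{\geq x}$ for the span of the generators of degree at least $x$. It is usually not a subcomplex.

\begin{definition}
A \emph{filtration of width $K$} on an interval of integers $J$ is a decreasing family of sub-$S^1$-complexes $F^x\subset C$, $x\in J$, each spanned by basis elements, such that
\[
C_{\geq x}\subset F^x\subset C_{\geq x-K}.
\]
\end{definition}

\begin{lemma}[Cutting lemma]\label{lem:cut}
Let $F$ be a filtration of width $K<c$ on the interval $[k-7c,k+7c]$, where $K$ is an integer. Suppose that $\hH_*(F^x/F^y)_{(p)}=0$ whenever $x\leq y$ both lie in $[k-7c,k-c]$ or both lie in $[k+c,k+7c]$. Then
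\[
\T_k(C;c)_{(p)}\cong\hH_k\bigl(F^{k-c}/F^{k+c}\bigr)_{(p)} .
\]
\end{lemma}

\begin{proof}
In total degree $k'$, the group $V^j$ is spanned by the monomials $u^ig$ of that degree for which the generator $g$ has degree at least $k'+2j$. Since $c\geq K+1$, in the three degrees $k'=k-1,k,k+1$ we have
\[
\hF^{k+2j+c}\subset V^j\subset\hF^{k+2j-c}\qquad\text{for }|j|\leq3c .
\]
In these degrees we therefore have two chains of inclusions,
\begin{gather*}
\hF^{k-c}\subset V^{-c}\subset\hF^{k-4c}\subset V^{-3c}\subset\hF^{k-7c},\\
\hF^{k+7c}\subset V^{3c}\subset\hF^{k+4c}\subset V^{c}\subset\hF^{k+c}.
\end{gather*}
Homology in degree $k$ involves only these three degrees. Dividing each term of the first chain by the corresponding term of the second, we obtain maps
\begin{multline*}
\hH_k\bigl(F^{k-c}/F^{k+7c}\bigr)\xrightarrow{\ \iota_1\ }H_k\bigl(V^{-c}/V^{3c}\bigr)\xrightarrow{\ \iota_2\ }\hH_k\bigl(F^{k-4c}/F^{k+4c}\bigr)\\
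\xrightarrow{\ \iota_3\ }H_k\bigl(V^{-3c}/V^{c}\bigr)\xrightarrow{\ \iota_4\ }\hH_k\bigl(F^{k-7c}/F^{k+c}\bigr).
\end{multline*}
Now localize at $p$. By the hypothesis and the exact sequences of triples, $\iota_2\iota_1$ and $\iota_4\iota_3$ are isomorphisms, and the three Tate groups are isomorphic to $\hH_k(F^{k-c}/F^{k+c})_{(p)}$. Hence $\iota_2$ is surjective and $\iota_3$ is injective. The image of $\iota_3\iota_2$, which is $\T_k(C;c)_{(p)}$, is thus isomorphic to the middle group.
\end{proof}

In both applications below, each $F^x$ is spanned by whole blocks. By (S1), ordering the blocks by period then filters $F^x/F^y$ by subcomplexes whose successive quotients are blocks. So the vanishing hypothesis can be checked one block at a time.

\section{Asymptotically finite contact manifolds}\label{sec:AF}

\subsection{Definition and statement}\label{sec:AFdef}
Following \cite{Es}, we call $(M,\xi)$ \emph{asymptotically finite} if there are non-degenerate contact forms $\alpha_r$ for $\xi$, numbers $d_r\to\infty$, and distinct simple closed orbits $\gamma_1(r),\dots,\gamma_m(r)$ of $\alpha_r$, with $m$ independent of $r$, such that:
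\begin{itemize}
\item each closed orbit of $\alpha_r$ with $|\mu|\leq d_r$ is an iterate of some $\gamma_i(r)$;
\item $\Delta(\gamma_i(r))$ converges to a limit $\Delta_i\neq0$;
\item the sign $\sigma_i$ and the type of $\gamma_i(r)$ do not depend on $r$.
\end{itemize}
The $\gamma_i(r)$ are the \emph{principal orbits}. Unlike \cite{Es}, we explicitly require $\Delta_i\neq0$ and constant type. The latter can be achieved by passing to a subsequence.

For $s<0$, set
\[
E(s)=\sum_{(i,l)}\sigma_i,
\]
where the sum runs over the pairs with $l\geq1$ and $l\Delta_i=s$, and $l$ is required to be odd if $\gamma_i(r)$ has type II.

\begin{proposition}\label{prop:AF}
Fix $s<0$. For all large primes $p$, the groups $\T_\epsilon(W;s,p)$ are finite, and
\[
\frac{|\T_{n}(W;s,p)|}{|\T_{n+1}(W;s,p)|}=p^{E(s)} .
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:AF}}
Put $K=2nm+1$. Choose $\delta>0$ such that no number $l\Delta_i$ other than $s$ lies within $\delta$ of $s$. Let $k$ and $c$ be as in Definition~\ref{def:T}, for either parity. We take $p$ odd and so large that
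\[
c>K+n+2,\qquad k+8c<-n,\qquad 8c+n+1<p\delta,\qquad p>|s/\Delta_i|\ \text{ for all }i .
\]

\emph{Step 1: the orbits of index close to $ps$.} Call a closed orbit of $\alpha_r$ \emph{relevant} if $|\mu-k|\leq8c$. For large $r$, every relevant orbit has the form $\gamma_i(r)^h$. By \eqref{eq:index}, we then have $\Delta(\gamma_i(r))<0$, and $h$ is bounded independently of $r$. We may therefore fix $r$ so large that
\begin{equation}\label{eq:close}
|\mu(\gamma_i(r)^h)-h\Delta_i|<n
\end{equation}
for all relevant orbits, and also for all pairs $(i,h)$ with $h\Delta_i=ps$. There are finitely many relevant orbits. Take $L$ larger than all their periods and put $C=C(\alpha_r,L)$. Then \eqref{eq:finiteL} applies.

Suppose that the multiplicity of a relevant orbit is divisible by $p$, say $h=pl$. By \eqref{eq:close},
\[
|l\Delta_i-s|\leq(8c+n+1)/p<\delta .
\]
Hence $l\Delta_i=s$ and $l<p$. Conversely, if $l\Delta_i=s$, then $\gamma_i(r)^{pl}$ is relevant, and in fact
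\begin{equation}\label{eq:core}
|\mu(\gamma_i(r)^{pl})-k|\leq n+1 .
\end{equation}

\emph{Step 2: a filtration of width $K$.} For distinct closed orbits $\gamma$ and $\gamma'$, write $\gamma\to\gamma'$ if some $\partial_j$ has a non-zero coefficient from a generator of $\gamma$ to a generator of $\gamma'$. In this case $\gamma'$ has smaller period than $\gamma$. Since $\partial_j$ has degree at least $-1$, it follows from (S3) and \eqref{eq:index} that
\begin{equation}\label{eq:step}
\mu(\gamma')\geq\mu(\gamma)-2,\qquad \Delta(\gamma')>\Delta(\gamma)-2n .
\end{equation}

For $|x-k|\leq7c$, let $F^x$ be spanned by the critical points, the orbits with $\mu\geq x-1$, and all orbits which can be reached from these by a chain of arrows. This is a decreasing family of sub-$S^1$-complexes, and $C_{\geq x}\subset F^x$. The critical points have degree at least $-n>x$. To show that $F$ has width $K$, it remains to prove that every orbit in $F^x$ has $\mu\geq x-K$.

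Suppose not. Shortening a chain at both ends, we find
\[
\beta_0\to\beta_1\to\dots\to\beta_t
\]
such that $\mu(\beta_0)\geq x-1$, $\mu(\beta_t)<x-K$, and $x-K\leq\mu(\beta_j)<x-1$ for $0<j<t$. By \eqref{eq:step}, we have $\mu(\beta_1)\geq x-3$ and $\mu(\beta_t)\geq x-K-2$. So $\beta_1,\dots,\beta_t$ are all relevant, and each is an iterate of a principal orbit with negative mean index.

If $1\leq j<j'$ and $\beta_j$, $\beta_{j'}$ cover the same principal orbit, then $\beta_{j'}$ has the smaller period and hence the smaller multiplicity. Because the mean index is negative, this gives
\begin{equation}\label{eq:return}
\Delta(\beta_{j'})>\Delta(\beta_j).
\end{equation}
Now travel from $\beta_1$ to $\beta_t$ as follows. Jump to the last term of the chain covering the same principal orbit as the current term. If this is not $\beta_t$, follow one arrow and repeat. Each arrow leads to a principal orbit not met earlier in this process, so at most $m-1$ arrows are used. By \eqref{eq:return}, the jumps do not lower $\Delta$. Hence $\Delta(\beta_t)\geq\Delta(\beta_1)-2n(m-1)$, and
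\[
\mu(\beta_t)>\mu(\beta_1)-2(n-1)-2n(m-1)\geq x-1-2nm=x-K .
\]
This is a contradiction.

\emph{Step 3: the Tate homology.} By (S3), a good orbit of multiplicity $h$ has Tate homology $\Z/h$ in degrees congruent to $\mu+1$ modulo $2$, and $0$ in the other degrees. The Tate homology of a bad orbit is $2$-torsion, and disappears upon localization at $p$.

Every block of $F^{k-7c}/F^{k+7c}$ is a relevant orbit. By Step 1, those with non-zero localized Tate homology are exactly the good orbits $\gamma_i(r)^{pl}$ with $l\Delta_i=s$. Since $p$ is odd, they correspond to the pairs $(i,l)$ counted by $E(s)$. By \eqref{eq:core}, they lie in $F^{k-c}$ and not in $F^{k+c}$. So Lemma~\ref{lem:cut} applies.

Let $k$ now be the smaller of the two values in Definition~\ref{def:T}. We may use the same $r$, $L$ and $F$ for $k$ and $k+1$. The quotients $F^{k\pm c}/F^{k+1\pm c}$ contain none of the orbits just found, so for both parities
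\[
\T_\epsilon(W;s,p)\cong\hH_\epsilon\bigl(F^{k-c}/F^{k+c}\bigr)_{(p)} .
\]
As $l<p$, each pair $(i,l)$ contributes a block with localized Tate homology $\Z/p$. This group lies in degrees congruent to $n$ if $\sigma_i=1$, and to $n+1$ if $\sigma_i=-1$. Finiteness passes through six-term exact sequences, and the ratio $|\hH_n|/|\hH_{n+1}|$ is multiplicative in them. The proposition follows. \qed

\subsection{Proof of Theorem~\ref{thm:AF}}
The groups $\T_\epsilon(W;s,p)$ do not depend on any contact form. Given two sequences of forms and a number $s<0$, apply Proposition~\ref{prop:AF} with a prime which is large enough for both. This shows that they have the same $E(s)$. For $\operatorname{Re}z>1$ we have
\begin{equation}\label{eq:zeta}
\sum_{s<0}E(s)\,|s|^{-z}=\zeta(z)\,Z(z),
\end{equation}
where $\zeta$ is the Riemann zeta function. Hence they have the same $Z$. \qed

\section{Periodic Reeb flows}\label{sec:per}

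In this section $M$ is connected, $TW$ is trivial, and $\alpha$ has a periodic Reeb flow. There are finitely many minimal periods, and they are commensurable. In particular, the set of periods is closed and discrete.

\subsection{The Tate homology of a block}
For a period $T$ and $\epsilon\in\Z/2$, let $\Lambda_\epsilon(T)$ be the multiset of sizes of the Jordan blocks of $e$ on $\bigoplus_{i\equiv\epsilon}H_i(S_T;\Q)$.

\begin{lemma}\label{lem:block}\leavevmode
\begin{enumerate}
\item If $T/p$ is not a period, then the Tate homology of the block $N_T$ vanishes after localization at $p$.
\item Fix a period $T$. For all large primes $p$, the localized Tate homology of the block $N_{pT}$ in degrees congruent to $n+\epsilon$ is
\[
\bigoplus_{\lambda\in\Lambda_\epsilon(T)}\Z/p^\lambda .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=N_T\times_{S^1}S^\infty$ be the Borel construction for the action of $\R/T\Z$. The orders of the isotropy groups are the multiplicities of the orbits. If none of them is divisible by $p$, then the fibers of $B\to S_T$ are $\Zp$-acyclic, and
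\begin{equation}\label{eq:Borel}
H_*(B;\Zp)\cong H_*(S_T;\Zp).
\end{equation}

If $T/p$ is not a period, then no multiplicity is divisible by $p$. By (S4) and \eqref{eq:Borel}, the localized Borel homology of the block vanishes in large degrees. This proves~(1).

For (2), note that \eqref{eq:Borel} holds for all large $p$. A homogeneous Jordan basis for $e$ over $\Q$ is a basis of $H_*(S_T;\Zp)$ for all but finitely many $p$. Also $N_{pT}=N_T$ as soon as $p$ exceeds the denominators of $T/\tau$ for all minimal periods $\tau$. We take $p$ large enough for all three statements.

The circle action on $N_{pT}$ is the action on $N_T$ composed with $w\mapsto w^p$. Its Borel construction $B'$ is therefore homotopy equivalent to the quotient of $(N_T\times S^\infty)\times S^\infty$ by the subgroup $\{(w^p,w)\}$ of $S^1\times S^1$. This quotient is a circle bundle over $B\times\CP^\infty$ with Euler class $\pm(e-pv)$, where $v$ is the Euler class of $S^\infty\to\CP^\infty$.

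For large $j$, the K\"unneth formula identifies $H_j(B\times\CP^\infty;\Zp)$ with
\[
P_j=\bigoplus_{i\equiv j\ (\mathrm{mod}\ 2)}H_i(S_T;\Zp),
\]
in such a way that cap product with $v$ becomes the identity. Cap product with the Euler class thus becomes $\pm(e-p)$. This map is injective, since $P_j$ is free and $e$ is nilpotent. The Gysin sequence now gives
\[
H_{j+1}(B';\Zp)\cong P_j/(e-p)P_j\qquad\text{for large }j .
\]
A Jordan block of size $\lambda$ contributes $\Zp[e]/(e^\lambda,e-p)=\Z/p^\lambda$. Together with (S4) and \eqref{eq:parity}, this proves (2).
\end{proof}

\begin{proposition}\label{prop:per}
Fix $s<0$, and let $p$ be a sufficiently large prime. If $\alpha$ is not negative, then $\T_*(W;s,p)=0$. If $\alpha$ is normalized, then
\[
\T_{n+\epsilon}(W;s,p)\cong
\begin{cases}
\displaystyle\bigoplus_{\lambda\in\Lambda_\epsilon(|s|)}\Z/p^\lambda&\text{if $|s|$ is a period},\\[3ex]
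0&\text{otherwise}.
\end{cases}
\]
\end{proposition}

\begin{proof}
Let $k$ and $c$ be as in Definition~\ref{def:T}. For large $p$ we have $k+7c<-n$ and $c>2n$. If $\alpha$ is not negative, all generators have degree at least $-n$ by (S1), and the claim follows from \eqref{eq:finiteL}.

Let $\alpha$ be normalized. The generators of the block $N_T$ have degrees in the interval $[-T-n,-T+n]$, so \eqref{eq:finiteL} holds for large $L$. Let $F^x\subset C(\alpha,L)$ be spanned by the blocks of period at most $n-x$. By (S1), this is a filtration of width $2n$ on $[k-7c,k+7c]$.

A block $N_T$ of $F^{k-7c}/F^{k+7c}$ satisfies
\[
|T/p+s|\leq(7c+n+1)/p,
\]
and the right-hand side tends to $0$ as $p\to\infty$. If the localized Tate homology of this block is non-zero, then $T/p$ is a period by Lemma~\ref{lem:block}(1). For large $p$ this forces $T/p=|s|$. Thus only the block $N_{p|s|}$ can contribute, and only when $|s|$ is a period. It lies in $F^{k-c}$ and not in $F^{k+c}$. The proposition now follows from Lemma~\ref{lem:cut} and Lemma~\ref{lem:block}(2).
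\end{proof}

\subsection{Proof of Theorem~\ref{thm:per}}
Rescale $\alpha$ so that it is normalized. If $T$ is a period, then $H_0(S_T;\Q)\neq0$. So by Proposition~\ref{prop:per}, a number $T>0$ is a period of $\alpha$ exactly when $\T_*(W;-T,p)\neq0$ for all large $p$. Applying the proposition to $\alpha'$, we see that $\alpha'$ is negative and, once normalized, has the same periods.

The cyclic decomposition of a finite abelian $p$-group is unique. Hence the two forms have the same multisets $\Lambda_0(T)$ and $\Lambda_1(T)$, and these determine the $\Z/2$-graded $\Q[e]$-module $H_*(S_T;\Q)$.

Each component $N$ of $N_T$ is a closed contact submanifold. If $\dim N=2d-1$, then $e^{d}=0$ on $N/S^1$, while $e^{d-1}\neq0$ because $\int_N\alpha\wedge(d\alpha)^{d-1}\neq0$. Thus $\dim N_T=2\lambda-1$, where $\lambda$ is the size of the largest Jordan block. By the Gysin sequence, the total Betti number of $N_T$ is twice the number of Jordan blocks. \qed

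\section{Handle attaching}\label{sec:handles}

\begin{lemma}\label{lem:handle}
Let $W'$ be obtained from a possibly disconnected Liouville domain $W$ by attaching subcritical handles over which the trivialization extends. Then $\T_\epsilon(W';s,p)\cong\T_\epsilon(W;s,p)$.
\end{lemma}

\begin{proof}
The transfer map is induced by morphisms of $S^1$-complexes \cite{Gu,GH}. It therefore gives $\Z[u]$-linear maps $A^l_*(W')\to A^l_*(W)$, compatible with the exact sequences
\[
\cdots\longrightarrow A^{l-1}_{*+2}\longrightarrow A^l_*\longrightarrow A^1_*\longrightarrow A^{l-1}_{*+1}\longrightarrow\cdots .
\]
For $l=1$ it is an isomorphism, by Cieliebak's theorem that subcritical handles do not change symplectic homology \cite{Ci,CO}. By the five lemma it is an isomorphism for all $l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
Part (1) follows from Lemma~\ref{lem:handle}, Proposition~\ref{prop:AF} and \eqref{eq:zeta}.

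For (2), let $W'$ be the boundary connected sum of the fillings $W_1$ and $W_2$. It fills $M_1\#M_2$ and has trivial tangent bundle. By Lemma~\ref{lem:handle},
\[
\T_*(W';s,p)\cong\T_*(W_1;s,p)\oplus\T_*(W_2;s,p).
\]
Normalize the two periodic forms. The mean index of a loop of symplectic matrices is an integer, so both flows have integer period. Choose $T>0$ at which both are the identity. By Proposition~\ref{prop:per}, for large $p$ the group $\T_*(W';-T,p)$ has at least two cyclic summands of order $p^n$.

Suppose that $M_1\#M_2$ had a periodic Reeb flow. By the same proposition, it would be negative, and after normalization $e$ would have two Jordan blocks of size $n$ on $H_*(S_T;\Q)$. But $M_1\#M_2$ is connected, so $H_{2n-2}(S_T;\Q)$ has dimension at most one. Hence $e^{n-1}$ has rank at most one, a contradiction. The last assertion follows from Section~\ref{sec:Brflow}.
\end{proof}

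\section{Brieskorn manifolds}\label{sec:Br}

\subsection{The Reeb flow}\label{sec:Brflow}
We recall some classical facts; see \cite{Br,KK}. The manifold $\Sigma(a)$ is $(n-2)$-connected. It is filled by its Milnor fiber, a Stein domain with trivial tangent bundle. Its contact structure has a contact form with Reeb flow
\[
(z_0,\dots,z_n)\longmapsto\bigl(e^{2\pi it/a_0}z_0,\dots,e^{2\pi it/a_n}z_n\bigr),
\]
and complex conjugation reverses the sign of this form. An orbit of period $t$ has mean index $-2\rho_at$, where
\[
\rho_a=1-\sum_i 1/a_i .
\]
So the form is negative exactly when $\Sigma(a)$ is of general type.

For a tuple $x$ of positive integers and an integer $t\geq1$, put
\[
f_x(t)=\#\{i: x_i\mid t\},\qquad \phi_x(t)=\max\{f_x(t)-1,\,0\}.
\]
By M\"obius inversion, $f_x$ determines $x$ up to order. The periods of the flow on $\Sigma(a)$ are the integers $t$ with $\phi_a(t)>0$. For such $t$, the set $N_t$ is the Brieskorn manifold whose exponents are the $a_i$ dividing $t$. It has dimension $2\phi_a(t)-1$.

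The total Betti number of $\Sigma(a)$ is $2+2\kappa(a)$, where
\[
\kappa(a)=\#\Bigl\{(\zeta_i):\ \zeta_i^{a_i}=1,\ \zeta_i\neq1,\ \prod_i\zeta_i=1\Bigr\}.
\]
Call an entry of a tuple \emph{isolated} if it is greater than $1$ and coprime to all the other entries. If $a$ has an isolated entry, then $\kappa(a)=0$.

Finally, we use Brieskorn's graph theorem in the form given in \cite[Section 9.3]{BG}. Join two exponents by an edge if they are not coprime. Then $\Sigma(a)$ is a rational homology sphere if and only if either there is an isolated exponent, or the component containing the even exponents has an odd number of vertices, any two of which have greatest common divisor $2$.

\subsection{Two arithmetic lemmas}
The function $\phi_x$ does not determine $x$ in general. We need two cases in which it does. Note that if $\phi_x=\phi_y$, then $f_x(t)=f_y(t)$ whenever $f_x(t)\geq2$. Hence, if $f_x(X)\geq2$, then $f_x(Xt)=f_y(Xt)$ for all $t$. Since $x_i\mid Xt$ exactly when $x_i/\gcd(x_i,X)$ divides $t$, we conclude that
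\begin{equation}\label{eq:contract}
\Bigl(\frac{x_i}{\gcd(x_i,X)}\Bigr)_i\quad\text{and}\quad\Bigl(\frac{y_i}{\gcd(y_i,X)}\Bigr)_i\quad\text{agree up to order.}
\end{equation}

\begin{lemma}\label{lem:iso}
Let $x=(x_0,\dots,x_n)$ and $y=(y_0,\dots,y_n)$, $n\geq2$, be tuples of positive integers with $\phi_x=\phi_y$. Suppose that $x_0$ is isolated and $\gcd(x_1,\dots,x_n)=1$. Then $y$ is a permutation of $x$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:contract} with $X=\lcm(x_1,\dots,x_n)$. After reordering, $y_1,\dots,y_n$ divide $X$, and $y_0=x_0w$ for some $w\mid X$. Put $x'=(x_1,\dots,x_n)$ and $y'=(y_1,\dots,y_n)$.

Let $t\mid X$, and let $\eta(t)$ be $1$ if $w\mid t$ and $0$ otherwise. Since $x_0>1$ is coprime to $X$, the equality $\phi_x=\phi_y$ at $t$ and at $x_0t$ reads
\begin{align}
\max\{f_{x'}(t)-1,0\}&=\max\{f_{y'}(t)-1,0\},\label{eq:a1}\\
f_{x'}(t)&=\max\{f_{y'}(t)+\eta(t)-1,0\}.\label{eq:a2}
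\end{align}
Suppose that $f_{x'}(t)\geq1$. Then \eqref{eq:a2} gives $f_{y'}(t)=f_{x'}(t)+1-\eta(t)\geq1$. Now \eqref{eq:a1} gives $f_{y'}(t)=f_{x'}(t)$, and so $w\mid t$.

Taking $t=x_1,\dots,x_n$, we find $w=1$. Thus $y_0=x_0$, and \eqref{eq:a2} shows that $f_{x'}=f_{y'}$ on the divisors of $X$. All entries of $x'$ and $y'$ divide $X$, so $y'$ is a permutation of $x'$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $x$ and $y$ be tuples of integers greater than $1$, of the same length, with $\phi_x=\phi_y$. Suppose that $x$ splits into two subtuples $x'$ and $x''$, each with at least two entries, such that every entry of $x'$ is coprime to every entry of $x''$. Then $y$ is a permutation of $x$.
\end{lemma}

\begin{proof}
Let $X'$ and $X''$ be the least common multiples of the two subtuples. By \eqref{eq:contract}, the number of entries of $y$ dividing $X'$ equals the length of $x'$, and likewise for $X''$. No entry of $y$ divides both, so every entry divides exactly one of them. An entry dividing $X''$ is coprime to $X'$. Hence \eqref{eq:contract} with $X=X'$ shows that these entries are those of $x''$. By symmetry, the other entries are those of $x'$.
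\end{proof}

\subsection{Proof of Theorem~\ref{thm:Br}}
Permuting coordinates gives a contactomorphism, so only the converse needs proof. Let $\Sigma(b)$ be contactomorphic to $\Sigma(a)$. Composing with complex conjugation if necessary, we may assume that the coorientations agree. We then have two periodic contact forms for one contact structure, which is filled by the Milnor fiber of $\Sigma(a)$. The manifold is simply connected, so the mean indices are those of Section~\ref{sec:Brflow}. By Theorem~\ref{thm:per}, $\rho_b>0$. From now on $a$ and $b$ play symmetric roles.

\emph{Step 1: the invariants.} Let $g_a$ be the greatest common divisor of the periods of $\Sigma(a)$, that is, of the numbers $\lcm(a_i,a_j)$ with $i\neq j$. Put $\tilde a_i=a_i/\gcd(a_i,g_a)$, so that $a_i\mid g_at$ exactly when $\tilde a_i\mid t$. Define $g_b$ and $\tilde b$ in the same way.

The normalized periods of $\Sigma(a)$ generate the group $2\rho_ag_a\Z$. So Theorem~\ref{thm:per} gives
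\begin{equation}\label{eq:inv}
\rho_ag_a=\rho_bg_b\qquad\text{and}\qquad\phi_{\tilde a}=\phi_{\tilde b}.
\end{equation}
It also gives, whenever $\phi_{\tilde a}(t)>0$,
\begin{equation}\label{eq:kappa}
\kappa\bigl(a_i:\tilde a_i\mid t\bigr)=\kappa\bigl(b_i:\tilde b_i\mid t\bigr).
\end{equation}

\emph{Step 2: three kinds of tuples.} By the graph theorem, each of $a$ and $b$ is of at least one of the following kinds, which we describe for $a$.
\begin{itemize}
\item[(A)] There is an isolated exponent $q$. Then $g_a$ is the greatest common divisor of the other exponents. Indeed, that number divides every period. Conversely, $g_a$ divides the least common multiple of two of the other exponents, so it is coprime to $q$, and it divides $qa_i$ for each other exponent $a_i$. The tuple $\tilde a$ is obtained by keeping $q$ and dividing the other exponents by $g_a$.
\item[(B)] All exponents are even, and their halves are pairwise coprime. Since there are at least four exponents, $g_a=2$ and $\tilde a=a/2$.
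\item[(C)] The tuple splits as in Lemma~\ref{lem:split}. Then there are two coprime periods, so $g_a=1$ and $\tilde a=a$.
\end{itemize}

If both $a$ and $b$ are of kind (C), the theorem follows from \eqref{eq:inv} and Lemma~\ref{lem:split}.

Otherwise we may assume that $a$ is of kind (A) or (B). Then $\tilde a$ has an isolated entry, and the remaining entries have greatest common divisor $1$. For kind (B) this uses $a\neq(2,\dots,2)$, which holds because $\rho_a>0$. By Lemma~\ref{lem:iso}, we may reorder $b$ so that $\tilde b=\tilde a$. If $b$ is of kind (C), then $b=\tilde b$ has an isolated entry, so it is also of kind (A). Hence both tuples are of kind (A) or (B).

\emph{Step 3: recovering the tuple from its reduction.} Set
\[
\theta_a=\rho_ag_a-1+\sum_i1/\tilde a_i ,
\]
and similarly for $b$. Then $\theta_a=\theta_b$ by \eqref{eq:inv}. From the descriptions in Step 2,
\begin{equation}\label{eq:theta}
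\theta_a=\begin{cases}(g_a-1)(1-1/q)&\text{for kind (A)},\\ 1&\text{for kind (B)}.\end{cases}
\end{equation}

Suppose first that $g_a\leq2$ and $g_b\leq2$. If $\theta_a=0$, then $a=\tilde a$. If $\theta_a=1$, then $a=2\tilde a$. In the remaining case, $a$ is obtained from $\tilde a$ by doubling every entry except $q=1/(1-\theta_a)$. The same rules produce $b$ from $\tilde b$ and $\theta_b$, so $a=b$.

Suppose finally that, say, $g=g_a\geq3$. Then $a$ is of kind (A), and we number the entries of both tuples so that $a_0=q$. Taking $t=\lcm(\tilde a_1,\dots,\tilde a_n)$ in \eqref{eq:kappa}, and counting only $g$-th roots of unity, we get
\[
\kappa(b_1,\dots,b_n)=\kappa(a_1,\dots,a_n)\geq\frac{(g-1)^n+(-1)^n(g-1)}{g}\geq(g-1)(g-2)\geq2,
\]
where we used $n\geq3$.

If $b$ were of kind (B), then in any solution counted by $\kappa(b_1,\dots,b_n)$ the squares $\zeta_i^2$ would have pairwise coprime orders and product $1$. All $\zeta_i$ would then equal $-1$, giving $\kappa\leq1$. So $b$ is of kind (A). None of $b_1,\dots,b_n$ is isolated, since $\kappa(b_1,\dots,b_n)\neq0$. Hence the isolated exponent of $b$ is $b_0=\tilde b_0=q$. Now \eqref{eq:theta} gives $g_b=g_a$, and therefore $b=a$. \qed

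\section{Examples}\label{sec:ex}

\begin{example}[Pairwise coprime exponents]\label{ex:coprime}
Let the exponents be pairwise coprime. Then each non-empty $N_t$ is a rational homology sphere, so $\chi(S_t)=\phi_a(t)$. The function $\phi_a$ equals $f_a-1$ plus the indicator function of the integers divisible by no $a_i$. Its mean value is therefore $\prod(1-1/a_i)-\rho_a$. The Morse--Bott formula for the MEC \cite{Es,KK} gives
\begin{equation}\label{eq:MEC}
\frac{1}{2|\rho_a|}\Bigl(\prod_i\Bigl(1-\frac1{a_i}\Bigr)-\rho_a\Bigr).
\end{equation}
This is $\chi^-$ when $\rho_a>0$ and $\chi^+$ when $\rho_a<0$.

If $\rho_a>0$, then $\Sigma(a)$ is asymptotically finite, by the Morse--Bott perturbation described in \cite[Section 7]{Es}. Comparing Propositions~\ref{prop:AF} and~\ref{prop:per} gives $E(-2\rho_at)=\chi(S_t)$. By \eqref{eq:zeta},
\[
Z(z)=(2\rho_a)^{-z}\Bigl(\prod_i\bigl(1-a_i^{-z}\bigr)-1+\sum_ia_i^{-z}\Bigr).
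\]
At $z=1$ this reduces to \eqref{eq:MEC}.
\end{example}

\begin{example}[Equal mean Euler characteristics]\label{ex:same}
The manifolds
\[
\Sigma(2,3,173,403)\qquad\text{and}\qquad\Sigma(2,3,215,277)
\]
are of general type and diffeomorphic to $S^5$. For them, the ratio $\prod(1-1/a_i)/\rho_a$ equals $138288/66263$ and $118128/56603$, respectively. Both fractions reduce to $48/23$. So both contact structures have $\chi^-=25/46$ and $\chi^+=0$. By Theorem~\ref{thm:Br}, they are not contactomorphic.
\end{example}

\begin{example}[Dimension five]\label{ex:five}
Brieskorn $5$-spheres with different sets of pairwise coprime exponents are never contactomorphic, whatever the sign of $\rho_a$. By Theorem~\ref{thm:Br}, it suffices to compare those with $\rho_a\leq0$. Written in increasing order, these tuples are
\[
(2,3,5,d),\qquad(2,3,7,d)\ \text{ with }11\leq d\leq41,\qquad(2,3,11,13).
\]
The MEC is a contact invariant for these manifolds \cite{KK}. By \eqref{eq:MEC}, it determines $\prod(1-1/a_i)/|\rho_a|$, which equals
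\[
\frac{8(d-1)}{d+30},\qquad\frac{12(d-1)}{42-d},\qquad 240,
\]
respectively. The first two expressions are strictly increasing in $d$. The first is less than $8$, and the second is never $240$ for integer $d$. The second is less than $8$ only for $d=11,13,17$. The first takes those three values at $d=481/16$, $569/11$ and $745$, and none of these is an integer coprime to $30$. So all the values are distinct.
\end{example}

\end{document}
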